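\documentclass[10pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Int}{}[section]
\newtheorem{Emp}[Thm]{}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cH}{\mathcal H}
\newcommand{\ov}{\overline}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\bs}{\backslash}
\newcommand{\shom}{\mathcal{H}om}
\newcommand{\step}[1]{\smallskip\noindent{\bf Step #1.}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ind}{Ind}
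\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\spr}{sp}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{Truncated buildings and the counting of $\ell$-adic local systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a curve over $\F_q$. Deligne conjectured that the number of irreducible $\ell$-adic local systems with prescribed local monodromy, fixed by the $m$-th power of Frobenius, depends on $m$ like the number of points of a variety. We prove this in every rank, genus and characteristic for all tame local monodromy which is indecomposable at one point.

In particular, we settle the case of a single point with principal unipotent monodromy, which the method of Deligne and Flicker does not reach. In this case we also express the number of local systems through numbers of indecomposable parabolic bundles.

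The proof adapts the method of stable traces on truncations, which Bezrukavnikov and Varshavsky developed for affine Springer fibers.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\begin{Int}
{\bf The goal of this work.}

Let $X$ be a smooth projective geometrically connected curve over $\F_q$, let $\ov X$ be its base change to $\ov\F_q$, let $\si$ be the Frobenius, and let $\ell\nmid q$ be a prime. A \emph{local datum} of rank $n$ consists of a reduced divisor $S\subset X$ and a $\si$-stable family $R=(R_s)_{s\in\ov S}$, where $R_s$ is an isomorphism class of $n$-dimensional $\ell$-adic representations of the inertia group at $s$.

Let $\Irr(R)$ be the set of isomorphism classes of irreducible $\ov{\mathbb Q}_\ell$-local systems on $\ov X\smallsetminus\ov S$ with local monodromy $R$. We denote by $C_R(m)$ the number of fixed points of $\si^m$ on $\Irr(R)$. It is finite by the work of L.~Lafforgue \cite{La}.

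We call a function of $m\geq1$ a \emph{Lefschetz function} if it is a finite sum
\[
m\mapsto\sum_i n_i\alpha_i^m,
\]
where the $n_i$ are integers and the $\alpha_i$ are $q$-Weil numbers. Deligne conjectured \cite[Conjecture~2.15(i)]{De2} that $C_R$ is always a Lefschetz function.

The number $C_R(m)$ counts cusp forms on $\GL_n$, and the main difficulty is to separate them from Eisenstein series. Deligne and Flicker \cite{DF} remove this difficulty by passing to a division algebra. They assume that $\ov S$ has at least two points and that every $R_s$ is \emph{principal unipotent}, that is, unipotent with a single Jordan block. Our goal is to show that one such point is enough, and that the tame monodromy at the other points can be arbitrary.
\end{Int}

\begin{Int}
{\bf Main results.} Let $n\geq2$.

(a) Our first result (Theorem~\ref{T:main}) asserts that \emph{$C_R$ is a Lefschetz function whenever $R$ is tame and some $R_s$ is indecomposable.} There is no condition on $n$, on $q$, on the genus, or on the eigenvalues of the local monodromies.

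(b) We deduce this from a statement on cusp forms of arbitrary level (Theorem~\ref{T:geom}), which also applies to wild ramification. For example, the Lefschetz property holds if we impose principal unipotent monodromy at one point and prescribe only the Artin conductors at finitely many other rational points (Corollary~\ref{C:cond}).

(c) Let $x\in X(\F_q)$, and let $C_n$ be the number of $\si$-fixed irreducible local systems of rank $n$ on $\ov X\smallsetminus\{x\}$ with principal unipotent monodromy. Set $h:=|\Pic^0(\F_q)|$. We show (Theorem~\ref{T:formula}) that
\begin{equation}\label{Eq:formula}
1+ht+\sum_{n\geq2}\bigl(h+(-1)^{n-1}C_n\bigr)t^n=\exp\Bigl(\sum_{j,e\geq1}a_j(e)\frac{t^{je}}{e}\Bigr).
\end{equation}
Here $a_j(e)$ is an explicit alternating sum of numbers of absolutely indecomposable parabolic bundles of rank $j$ over $\F_{q^e}$.

(d) We do not prove Deligne's conjecture in full, since the indecomposable point is essential to our argument. We also do not address his prediction for the sum $\sum_i n_i$.
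\end{Int}

\begin{Int}
{\bf Stable traces.} The strategy comes from the work of Bezrukavnikov and Varshavsky \cite{BV}. They express depth zero characters through affine Springer fibers, which need not be of finite type. They exhaust such a fiber by truncations and show that the trace of an elliptic twist of Frobenius on the truncations is eventually constant. A trace formula is then applied to one truncation, and Lusztig's theorem on Springer fibers identifies the local terms.

We treat a global problem in the same way. The affine Springer fiber is replaced by an infinite cell complex of parabolic bundles, and ellipticity is replaced by the Steinberg condition at one point. The additional requirement is that one truncation must work for all the fields $\F_{q^m}$ at once.
\end{Int}

\begin{Int}
{\bf Outline of proofs.}

(a) For each $m$ we consider the space $\cM_m$ of bundles over $\F_{q^m}$ with a real filtration at the Steinberg point and a level structure elsewhere. It is a finite union of arithmetic quotients of a building. By a theorem of Harder, its cohomology in positive degrees consists of the cusp forms that we want to count.

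(b) We retract $\cM_m$ onto a region where the Harder--Narasimhan slopes are bounded independently of $m$. This region has a finite simplicial model, whose simplices come from the $\F_{q^m}$-points of spaces of finite type over $\F_q$.

(c) We single out a tame local monodromy by a test function which is the trace of Frobenius on a complex built from the Grothendieck--Springer sheaf.

(d) By the trace formulas of Hopf and Grothendieck, $C_R$ is then a quotient of a Lefschetz function by the order of a connected group. Since $C_R$ takes integer values, the Hadamard quotient theorem removes the denominator.
\end{Int}

\begin{Int}
{\bf Comparison with earlier work.}

(a) The problem goes back to Drinfeld \cite{Dr}, who treated unramified local systems of rank two. Apart from \cite{DF}, the closest results are the following. Flicker \cite{Fl} treated a single principal unipotent point in rank two. Yu treated the unramified case in every rank \cite{Yu1} and all tame data in rank two \cite{Yu2}. He also treated tame data satisfying a genericity condition on the eigenvalues \cite{Yu3}, extending unpublished work of Arinkin. To our knowledge, for $n\geq3$ even the case of a single principal unipotent point was open.

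(b) The use of Harder--Narasimhan filtrations to describe quotients of buildings near infinity goes back to Serre \cite{Se}, Harder \cite{Ha} and Quillen \cite{Gr}. For $n=2$, the Euler characteristic of the quotient was computed by Gekeler \cite{Ge}. The numbers of indecomposable bundles which occur in \eqref{Eq:formula} were determined by Schiffmann \cite{Sch} and Mellit \cite{Me}.
\end{Int}

\begin{Int}\label{E:conv}
{\bf Notation and conventions.}

(a) We fix an isomorphism $\ov{\mathbb Q}_\ell\simeq\CC$. Let $g$ be the genus of $X$. We write $X_m$ for the base change of $X$ to $\F_{q^m}$, $k_m$ for its function field, and $\A_m$ for the adeles of $k_m$. For a divisor $Z\subset X$, we write $Z_m$ for the set of closed points of $X_m$ above $Z$.

(b) For an effective divisor $N$, let $G_N:=\operatorname{Res}_{N/\F_q}\GL_n$. It is a connected algebraic group, and we set $G_{N,m}:=G_N(\F_{q^m})$. We denote by $K(N)$ the principal congruence subgroup of level $N$.

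(c) For a virtual representation $V$ of a finite group $H$ and a class function $f$, we set $\langle V,f\rangle:=|H|^{-1}\sum_{\gamma\in H}\Tr(\gamma,V)f(\gamma^{-1})$.

(d) A sequence $f=(f_m)_{m\geq1}$ of virtual characters of the groups $G_{N,m}$ is called \emph{geometric} if there are mixed complexes $\mathcal F^\pm$ on $G_N$ such that $f_m(\gamma)=\Tr(\si^m,\mathcal F^+_\gamma)-\Tr(\si^m,\mathcal F^-_\gamma)$ for all $m$ and $\gamma$. On stalks, $\si$ acts as the geometric Frobenius.

(e) If $\si$ permutes a finite set $J$ and $\si^m$ has $z(m)$ cycles on $J$, then
\begin{equation}\label{Eq:sign}
(-1)^{z(m)}=(-1)^{|J|}\sgn(\si|_J)^m.
\end{equation}
Multiplication by this sign preserves both Lefschetz functions and geometric sequences.
\end{Int}

\begin{Int}
{\bf Plan of the paper.} In Section~1 we construct the test functions. In Section~2 we introduce the spaces $\cM_m$ and describe their cohomology. In Section~3 we show that the truncations of $\cM_m$ stabilize uniformly in $m$. The main results are formulated in Section~4 and proved in Section~5. Appendix~A contains the division lemma for Lefschetz functions.
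\end{Int}

\section{Springer fibers and tame local monodromy}

\subsection{The Grothendieck--Springer complex}

\begin{Emp}\label{E:tame}
{\bf Set up.} Let $N$ be a non-empty reduced divisor, and let $R$ be a tame local datum of rank $n$ on $N$.

(a) Since $R$ is $\si$-stable, the eigenvalues of inertia are roots of unity. Thus
\[
R_s=\bigoplus_\chi\chi\otimes U_{\la(s,\chi)},
\]
where $\chi$ runs over the tame characters of finite order, $\la(s,\chi)$ is a partition of some $n_{(s,\chi)}\geq0$, and $U_\la$ is the unipotent representation of Jordan type $\la$. Let $\Omega$ be the set of pairs $\omega=(s,\chi)$ with $n_\omega>0$. Then $\si$ permutes $\Omega$ and preserves the function $\omega\mapsto\la(\omega)$.

(b) Let $J$ be the set of pairs $(\omega,i)$ with $1\leq i\leq n_\omega$, on which $\si$ acts through $\Omega$. This action defines an $\F_q$-structure on $T:=\mathbb G_m^J$, and we embed $T$ in $G_N$ as a maximal torus. We identify tame characters with Kummer sheaves. Their exterior product is a $\si$-stable local system $\mathcal L$ on $T$, and we give it the Weil structure which is trivial at $1$. The stabilizer of $\mathcal L$ in the Weyl group is $W:=\prod_{\omega}S_{n_\omega}$.

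(c) For $w\in W$ and $m\geq1$, the Frobenius $w\si^m$ defines a maximal torus of $G_N$ over $\F_{q^m}$, and $\mathcal L$ defines a character of its group of rational points. Let $R_{w,m}$ be the corresponding Deligne--Lusztig virtual character of $G_{N,m}$ \cite{DL}.
\end{Emp}

The following result is due to Lusztig \cite[Propositions~8.15 and 9.2]{Lu} (compare \cite[Theorem~1.3.4]{BV}). It holds for every $q$ by \cite[Theorem~5.5]{Sh}.

\begin{Thm}\label{T:lus}
Let $\mathcal K$ be the direct image of $\mathcal L$ under the Grothendieck--Springer map of $G_N$. Then $\mathcal K$ is a mixed complex with compatible actions of $W$ and $\si$, and $\Tr(w\si^m,\mathcal K_\gamma)=R_{w,m}(\gamma)$ for all $w\in W$, $m\geq1$ and $\gamma\in G_{N,m}$.
\end{Thm}

\subsection{Test functions}

\begin{Emp}\label{E:green}
{\bf Notation.} Fix $m$, and let $O$ run over the orbits of $\si^m$ on $\Omega$. Write $n_O$ and $\la(O)$ for the values of $n_\omega$ and $\la(\omega)$ on $O$, and set $W_m:=\prod_OS_{n_O}$.

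Taking products along the orbits gives a map $W\to W_m$, $w\mapsto(w_O)_O$, all of whose fibers have the same size. The character $R_{w,m}$ depends only on the conjugacy class of $(w_O)_O$. For a virtual character $\psi$ of $W_m$, we set
\[
R_m(\psi):=\frac{\varepsilon_m}{|W|}\sum_{w\in W}\psi\bigl((w_O)_O\bigr)R_{w,m},\qquad \varepsilon_m:=(-1)^{n|N_m|+\sum_On_O}.
\]
The map $R_m$ is an isometry, and it takes irreducible characters of $W_m$ to irreducible characters of $G_{N,m}$ (see \cite{DL,LS}).
\end{Emp}

\begin{Emp}\label{E:llc}
{\bf Generic representations.} Let $\pi$ be an irreducible generic representation of $\prod_{v\in N_m}\GL_n((k_m)_v)$. By its local monodromy we mean the restriction to inertia of its $\ell$-adic Langlands parameter. We recall the following standard description of $\pi^{K(N)}$.

(a) If the local monodromy is not tame, then $\pi^{K(N)}=0$.

(b) If it is tame and its semisimplification differs from that of $R$, then $\pi^{K(N)}$ is orthogonal to every $R_{w,m}$.

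(c) Suppose that it has the same semisimplification as $R$, with Jordan types $\mu(O)$. Then the character of $\pi^{K(N)}$ is $R_m\bigl(\bigotimes_O\Ind_{S_{\mu(O)}}^{S_{n_O}}\sgn\bigr)$, where $S_\mu$ denotes the Young subgroup.

Indeed, consider a discrete series representation. It has non-zero invariants under the first congruence subgroup exactly when its parameter is tame. In this case the invariants form the generic irreducible representation in the Lusztig series given by the inertial characters (see \cite{SZ,BH}). Every irreducible generic representation is parabolically induced from discrete series, and taking invariants turns parabolic induction into Harish-Chandra induction. We normalize the identification in \ref{E:tame}(b) to agree with local class field theory.
\end{Emp}

\begin{Prop}\label{P:test}
There is a geometric sequence $f$ with the following property. For every $m$ and every $\pi$ as in \ref{E:llc}, the number $\langle\pi^{K(N)},f_m\rangle$ is $1$ if $\pi$ has local monodromy $R$, and is $0$ otherwise.
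\end{Prop}

\begin{proof}
\step1 The characters $\Ind_{S_\mu}^{S_a}\sgn$, where $\mu$ runs over the partitions of $a$, form a $\Z$-basis of the character ring of $S_a$. Let $(\phi_\la)$ be the dual basis, and set
\[
f_m:=R_m\Bigl(\bigotimes_O\phi_{\la(O)}\Bigr).
\]
By \ref{E:green} and \ref{E:llc}, this is a virtual character with the required pairings.

\step2 Choose $\Z/2$-graded representations $V_\la$ with supercharacters $\phi_\la$, and form the graded tensor product $V:=\bigotimes_{\omega\in\Omega}V_{\la(\omega)}$. The group $W$ acts on $V$, and $\si$ permutes the factors with Koszul signs. The supertrace of $w\si^m$ on $V$ is $\prod_O\phi_{\la(O)}(w_O)$.

By Theorem~\ref{T:lus}, the function $\varepsilon_mf_m$ is therefore the supertrace of $\si^m$ on the mixed complex $(\mathcal K\otimes V)^W$. Finally, $\sum_On_O$ and $|N_m|$ are the numbers of cycles of $\si^m$ on $J$ and on $\ov N$. Hence $f$ is geometric by \eqref{Eq:sign}.
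\end{proof}

\section{Filtered bundles and quotients of buildings}

From now on, $D\subset X$ is a non-empty reduced divisor of degree $d$, and $N$ is an effective divisor disjoint from $D$, possibly empty or non-reduced.

\subsection{Filtered bundles}

\begin{Emp}
{\bf Definitions.} We work over an algebraic extension of $\F_q$.

(a) A \emph{filtered bundle} $E$ is a vector bundle on $X\smallsetminus D$ together with an increasing right-continuous family $(E_t)_{t\in\mathbb R}$ of extensions to $X$ such that $E_{t+1}=E_t(D)$. Equivalently, it is a vector bundle on $X\smallsetminus D$ with a norm at each point of $D$. A vector bundle $F$ on $X$ gives the filtered bundle $F_t=F(\lfloor t\rfloor D)$, and we call such filtered bundles \emph{ordinary}.

(b) We set $\deg E:=\int_0^1\deg E_t\,dt$ and $E[a]_t:=E_{t+a}$. The shift $[a]$ increases slopes by $ad$ and does not change $E$ outside $D$. The determinant $\det E$ is a filtered line bundle of degree $\deg E$.

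(c) Subbundles and quotients carry induced filtrations, and the resulting exact sequences split locally. As for parabolic bundles, $E$ has a Harder--Narasimhan (HN) filtration, which is compatible with extension of the ground field.

(d) Let $\mu_1\geq\dots\geq\mu_n$ be the HN slopes of $E$, repeated with multiplicities. We call the differences $\mu_i-\mu_{i+1}$ the \emph{gaps} of $E$, and $\spr(E):=\mu_1-\mu_n$ its \emph{spread}. We also write $\mu_{\max}=\mu_1$ and $\mu_{\min}=\mu_n$.
\end{Emp}

\begin{Lem}\label{L:van}
Set $c_0:=\max(2g-2+\deg N+d,\,0)$. Let $A$ and $B$ be filtered bundles such that $\mu_{\min}(A)-\mu_{\max}(B)>c_0$. Then every extension of $B$ by $A$ splits, and the restriction map $\Hom(B,A)\to\Hom(B|_N,A|_N)$ is surjective.
\end{Lem}

\begin{proof}
Let $\shom(B,A)$ be the sheaf of maps respecting the filtrations. Both assertions follow from the vanishing of $H^1(X,\shom(B,A)(-N))$.

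A computation in a splitting basis shows that the dual of $\shom(B,A)$ is contained in $\shom(A,B)(D)$. By Serre duality, the dual of our group therefore embeds in $\Hom(A,B\otimes\Omega^1_X(N+D))$. This space is zero by the assumption on slopes.
\end{proof}

\begin{Emp}\label{E:types}
{\bf Types and weights.}

(a) A \emph{type} is a collection $\tau=(\tau_y)_{y\in\ov D}$ of non-empty subsets of $\Z/n$. Types are the faces of the polysimplex $\Delta:=\prod_{y\in\ov D}\Delta^{n-1}$, where the vertices of $\Delta^{n-1}$ are indexed by $\Z/n$. The faces of the polysimplex $\Delta^{\si^m}$ correspond to the $\si^m$-stable types.

(b) A \emph{chain of type $\tau$} is a vector bundle of rank $n$ on $\ov X\smallsetminus\ov D$ together with lattices $\Lambda_{y,i}$ at each $y\in\ov D$, indexed by the integers $i$ whose class lies in $\tau_y$. We require that:
\begin{itemize}
\item $\Lambda_{y,i}\subseteq\Lambda_{y,j}$, with quotient of length $j-i$, for $i\leq j$;
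\item $\Lambda_{y,i+n}=\Lambda_{y,i}(y)$;
\item the extension to $\ov X$ given by the lattices $\Lambda_{y,i_y}$ has degree $\sum_yi_y$.
\end{itemize}
Chains of type $\tau$ form an algebraic stack $\Bun_\tau$, and $\bigsqcup_\tau\Bun_\tau$ is defined over $\F_q$.

(c) Let $\cE$ be a chain of type $\tau$, and let $w=(w_{y,i})$ be a point of the closed face $\tau$. At $y$, choose a uniformizer $\varpi$ and a basis $e_1,\dots,e_n$ such that $\Lambda_{y,i}$ is spanned by $\varpi^{-1}e_1,\dots,\varpi^{-1}e_i,e_{i+1},\dots,e_n$ for all relevant $0\leq i<n$. Define a filtered bundle $\cE(w)$ by the lattices
\[
\bigoplus_j\varpi^{-\lfloor t+b_j\rfloor}\cO_y\,e_j,\qquad b_j:=\sum_{i=j}^{n-1}w_{y,i}-\sum_{i=0}^{n-1}\frac in\,w_{y,i}.
\]
This is the usual description of the building of $\SL_n$ by norms. The lattices which occur in $\cE(w)$ are the $\Lambda_{y,i}$ with $w_{y,i}>0$. Every filtered bundle of rank $n$ whose determinant is ordinary of degree zero equals $\cE(w)$ for a unique chain $\cE$ and a unique interior point $w$.

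(d) The basis in (c) can be chosen compatibly with any given subbundle. Hence the degree of this subbundle of $\cE(w)$ is an affine function of $w$, and only finitely many linear parts occur. Consequently the HN slopes of $\cE(w)$ are continuous in $w$, and \emph{$\spr(\cE(w))$ is a convex function of $w$.}
\end{Emp}

\subsection{The spaces $\cM_m$}

\begin{Emp}\label{E:M}
{\bf Construction.}

(a) Let $\cM_m$ be the set of isomorphism classes of pairs $(E,\alpha)$. Here $E$ is a filtered bundle of rank $n$ on $X_m$ whose determinant is ordinary of degree zero, and $\alpha$ is a trivialization of $E|_N$. The group $G_{N,m}$ acts on $\cM_m$ by changing $\alpha$.

(b) Let $\GL_n(\A_m)^0$ be the kernel of $\deg\circ\det$. Let $\cB$ be the product of the buildings of $\SL_n$ at the places in $D_m$, and let $G^1_D$ be the product over these places of the groups of matrices with unit determinant. The adelic description of bundles gives
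\[
\cM_m=\GL_n(k_m)\bs\bigl(\GL_n(\A_m)^0\times\cB\bigr)/\bigl(G^1_D\times K(N)^D\bigr),
\]
where the superscript $D$ means that the places in $D_m$ are omitted.

(c) By strong approximation, $\cM_m$ is a finite disjoint union of quotients $\Gamma\bs\cB$. They are indexed by the isomorphism classes of line bundles of degree zero on $X_m$ with a trivialization on $N$.

Suppose that $N\neq\emptyset$. The determinant of an element of $\Gamma$ is a constant congruent to $1$ modulo $N$. Hence each $\Gamma$ is a congruence subgroup of $\SL_n(k_m)$.

(d) The groups $\Gamma$ preserve types. Thus $\cM_m$ is a regular polysimplicial complex of dimension $r_m:=(n-1)|D_m|$, and each closed cell maps homeomorphically onto a face of $\Delta^{\si^m}$. The cells of type $\tau$ are the isomorphism classes of $\F_{q^m}$-points of $\Bun_\tau$ with a trivialization on $N$.
\end{Emp}

\subsection{Cohomology}

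\begin{Emp}\label{E:laf}
{\bf Cusp forms and local systems.} Let $n\geq2$. Consider the cuspidal representations $\pi$ of $\GL_n(\A_m)$ which are unramified outside $D\cup N$ and are unramified twists of the Steinberg representation at every place in $D_m$. Let $\Pi_m$ be the set of these $\pi$, taken up to twist by the characters $z^{\deg\det}$.

By \cite{La}, such a $\pi$ corresponds to an irreducible Weil sheaf, compatibly with the local correspondence at every place. Its restriction to $\ov X\smallsetminus(\ov D\cup\ov N)$ is semisimple and has principal unipotent monodromy along $\ov D$. This restriction is therefore irreducible, and so $\pi$ is not isomorphic to any of its non-trivial twists by $z^{\deg\det}$.

It follows that $\Pi_m$ is in bijection with the set of $\si^m$-fixed irreducible local systems of rank $n$ on $\ov X\smallsetminus(\ov D\cup\ov N)$ with principal unipotent monodromy along $\ov D$. Recall also that all local components of $\pi$ are generic. We write $\pi^{K(N)}$ for the representation of $G_{N,m}$ on the $K(N)$-invariants of $\bigotimes_{v\in N_m}\pi_v$.
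\end{Emp}

We use the following theorem of Harder \cite{Ha}.

\begin{Thm}\label{T:harder}
Let $n\geq2$, and let $\Gamma$ be the intersection of $\SL_n(k_m)$ with a compact open subgroup of $\SL_n(\A_m^D)$. Then $H^j(\Gamma\bs\cB,\CC)=0$ for $j\neq0,r_m$. The dimension of $H^{r_m}(\Gamma\bs\cB,\CC)$ is finite, and it equals the multiplicity of the Steinberg representation in the discrete part of $L^2(\Gamma\bs\prod_{y\in D_m}\SL_n((k_m)_y))$.
\end{Thm}

\begin{Prop}\label{P:coh}
Assume that $n\geq2$ and $N\neq\emptyset$. Let $Z\subseteq G_N$ be the connected subgroup of elements whose determinant is a constant. Then $H^j(\cM_m,\CC)=0$ for $j\neq0,r_m$, and we have isomorphisms of $G_{N,m}$-representations
\[
H^0(\cM_m,\CC)\simeq\Bigl(\Ind_{Z(\F_{q^m})}^{G_{N,m}}1\Bigr)^{\oplus|\Pic^0(\F_{q^m})|},\qquad
H^{r_m}(\cM_m,\CC)\simeq\bigoplus_{\pi\in\Pi_m}\pi^{K(N)}.
\]
\end{Prop}

\begin{proof}
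The vanishing and the description of $H^0$ follow from \ref{E:M}(c) and Theorem~\ref{T:harder}. It remains to describe $H^{r_m}$.

\step1 Let $I_D$ be the standard Iwahori subgroup at $D$. The top cochains of $\cM_m$ are the functions on $\GL_n(k_m)\bs\GL_n(\A_m)^0/I_DK(N)^D$. Let $\cH$ be the space of square-integrable cochains which are \emph{harmonic}, meaning that their sum over the chambers of $\cB$ through any panel is zero. These are the Iwahori-fixed vectors in the Steinberg-isotypic part of $L^2$. By Theorem~\ref{T:harder}, we have $\dim\cH=\dim H^{r_m}(\cM_m,\CC)$.

\step2 The elements of $\cH$ are square-integrable automorphic forms. They are cuspidal, because no local component of a residual representation of $\GL_n$ is generic \cite{MW}. Hence they have finite support.

A harmonic cochain of finite support is orthogonal to every coboundary. So the equivariant map $\cH\to H^{r_m}(\cM_m,\CC)$ is injective, and by Step~1 it is bijective.

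\step3 Choose an idele $a$ of degree one, and view it as a central element. Then $\GL_n(\A_m)^0$ is one of the $n$ cosets of itself in $\GL_n(\A_m)/a^{\Z}$. By \ref{E:laf}, each class in $\Pi_m$ has exactly $n$ representatives on which $a$ acts trivially, and the twists of order dividing $n$ permute them simply transitively.

By multiplicity one, each class therefore contributes exactly one copy of $\pi$ to the cusp forms on $\GL_n(k_m)\bs\GL_n(\A_m)^0$. The harmonic vectors of $\pi_y$ form a line for each $y\in D_m$. Thus $\cH\simeq\bigoplus_{\pi\in\Pi_m}\pi^{K(N)}$.
\end{proof}

\section{Stabilization of truncations}

\subsection{The retraction}

Set $c:=c_0+1$, where $c_0$ is as in Lemma~\ref{L:van}. Note that $c$ does not depend on $m$. For a real number $\rho$, let $\cM_m^{<\rho}$ and $\cM_m^{\leq\rho}$ be the loci where $\spr(E)<\rho$ and $\spr(E)\leq\rho$.

\begin{Prop}\label{P:retr}
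For every $\rho>(n-1)c$ and every $m$, the inclusions of $\cM_m^{<\rho}$ and of $\cM_m^{\leq\rho}$ into $\cM_m$ are homotopy equivalences.
\end{Prop}

\begin{proof}
We construct a homotopy $h_s$, $0\leq s\leq1$, which shrinks the gaps larger than $c$.

\step1 Let $(E,\alpha)\in\cM_m$ have slopes $\mu_i$ and gaps $\delta_i$. Define $\mu_1(s)\geq\dots\geq\mu_n(s)$ by requiring that their sum is zero and that their gaps are
\[
\delta_i(s):=\delta_i-s\max(\delta_i-c,0).
\]
Choose a flag of subbundles of $E$ which consists of HN steps with gap $>c_0$ and contains all HN steps with gap $>c$. Let $Q_1,\dots,Q_l$ be its graded pieces, in order of decreasing slope.

The difference $\mu_i(s)-\mu_i$ is the same for all slopes $\mu_i$ of a given piece $Q_j$, and we denote it by $da_j$. By Lemma~\ref{L:van}, the flag has a splitting $\iota:\bigoplus_jQ_j\to E$. We set
\[
h_s(E,\alpha):=\Bigl(\bigoplus_jQ_j[a_j],\ \alpha\circ\iota|_N\Bigr).
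\]
Since $\sum_ja_j\rk Q_j=0$, the determinant is unchanged. So this is a point of $\cM_m$, and its HN slopes are the $\mu_i(s)$.

\step2 We show that this point does not depend on the choices. Another splitting has the form $\iota\circ u$ with $u\in1+\bigoplus_{i<j}\Hom(Q_j,Q_i)$. The gaps between the shifted pieces $Q_j[a_j]$ are still larger than $c_0$. By Lemma~\ref{L:van}, there is therefore an automorphism
\[
u'\in1+\bigoplus_{i<j}\Hom(Q_j[a_j],Q_i[a_i])
\]
with $u'|_N=u|_N$. It identifies the two resulting pairs.

Adding to the flag a step with gap at most $c$ changes nothing either, because the two adjacent pieces are then shifted by the same amount.

\step3 We show that $h$ is continuous. It suffices to check this on a closed cell, given by a chain $\cE$, near a point $w_0$.

Take the flag of all HN steps of $\cE(w_0)$ with gap $>c_0$. By \ref{E:types}(d), this flag is an allowed choice in Step~1 for every $w$ close to $w_0$. Choose a splitting of it for one such $w$ in the interior of the cell. This splitting respects every lattice of $\cE$, so it is a splitting for all $w$.

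Thus, near $w_0$, the map $(s,w)\mapsto h_s(\cE(w),\alpha)$ is obtained from one fixed decomposition of the generic fiber. One rescales the norms on the summands by factors which depend continuously on $(s,w)$. This is a continuous map to $\cB$, followed by the projection to $\cM_m$.

\step4 We have $h_0=\mathrm{id}$. The map $h_1$ takes values in the locus where all gaps are at most $c$, and every $h_s$ fixes this locus pointwise. The spread is at most $(n-1)c$ on this locus, and it does not increase with $s$. Hence $\cM_m$, $\cM_m^{<\rho}$ and $\cM_m^{\leq\rho}$ all deformation retract onto the same subspace.
\end{proof}

\subsection{A finite model}

Fix $\rho>(n-1)c$.

\begin{Emp}\label{E:Y}
{\bf Construction.}

(a) Let $\mathcal U_\tau\subseteq\Bun_\tau$ be the locus of chains $\cE$ such that $\spr(\cE(w))<\rho$ for some $w$ in the face $\tau$. By continuity, it does not matter whether we use the open or the closed face.

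For fixed $w$ the spread is upper semicontinuous in families, so $\mathcal U_\tau$ is open. The vector bundles underlying its points have fixed degree and bounded spread, so $\mathcal U_\tau$ is of finite type.

(b) For $j\geq0$, let $\mathcal Y_j$ be the stack of sequences of types $\tau_0\subsetneq\dots\subsetneq\tau_j$ together with a chain of type $\tau_j$ whose subchain of type $\tau_0$ lies in $\mathcal U_{\tau_0}$. It is defined over $\F_q$ and is of finite type. It is empty for large $j$.

(c) Choose a divisor $N'\geq N$, disjoint from $D$, such that no object of any $\mathcal Y_j$ has a non-trivial automorphism which is trivial on $N'$. This is possible by boundedness. The objects of $\mathcal Y_j$ with a trivialization on $N'$ then form an algebraic space $Y_j$ of finite type over $\F_q$, on which $G_{N'}$ acts.

Let $\mathrm{pr}:G_{N'}\to G_N$ be the projection. It is surjective on $\F_{q^m}$-points, and we denote its kernel on these points by $K'_m$.
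\end{Emp}

\begin{Prop}\label{P:model}
For every $m$, we have an equality of virtual representations of $G_{N,m}$
\[
\sum_j(-1)^j\,H^j(\cM_m,\CC)=\sum_j(-1)^j\,\CC\bigl[Y_j(\F_{q^m})/K'_m\bigr].
\]
\end{Prop}

\begin{proof}
\step1 Set $U:=\cM_m^{<\rho}$. By Proposition~\ref{P:retr}, we may replace $\cM_m$ by $U$. Let $P$ be the poset of cells whose interior meets $U$. Since $U$ is open, a cell which has a face in $P$ itself lies in $P$.

Give $P$ the topology whose open sets are the upward closed subsets. Then the map $U\to P$, which sends a point to its cell, is continuous and equivariant. The preimage of $\{e':e'\geq e\}$ is the intersection of $U$ with the open star of $e$. By the convexity in \ref{E:types}(d), this intersection is star-shaped about any point of $U$ in the interior of $e$, so it is contractible.

By McCord's theorems \cite{McC}, $U$ therefore has the same cohomology as the order complex of $P$, compatibly with the action of $G_{N,m}$.

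\step2 Consider a cell of $\cM_m$, given by a chain $\cE$ of a $\si^m$-stable type $\tau$. It lies in $P$ if and only if $\spr(\cE(w))<\rho$ for some \emph{$\si^m$-invariant} $w$ in the face $\tau$. The function $w\mapsto\spr(\cE(w))$ is convex and $\si^m$-invariant. Averaging $w$ over its orbit, we see that the cell lies in $P$ if and only if $\cE\in\mathcal U_\tau$.

\step3 A $j$-simplex $e_0<\dots<e_j$ of the order complex is determined by the cell $e_j$ and by the types of the $e_i$. The only condition on these data is that $e_0\in P$.

By Step~2, the $j$-simplices are thus the isomorphism classes of $\F_{q^m}$-points of $\mathcal Y_j$ with a trivialization on $N$. They form the finite set $Y_j(\F_{q^m})/K'_m$. The group $G_{N,m}$ preserves the order of the vertices, so the assertion follows from the Hopf trace formula.
\end{proof}

\section{Formulation of the results}

\subsection{Main results}

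Let $n\geq2$.

\begin{Thm}\label{T:geom}
Let $D$ be a non-empty reduced divisor, let $N$ be an effective divisor disjoint from $D$, and let $f$ be a geometric sequence on $G_N$. Then
\[
m\mapsto\sum_{\pi\in\Pi_m}\langle\pi^{K(N)},f_m\rangle
\]
is a Lefschetz function, and the Weil numbers which occur in it are algebraic integers.
\end{Thm}

\begin{Thm}\label{T:main}
Let $R$ be a tame local datum of rank $n$ such that $R_s$ is indecomposable for some $s\in\ov S$. Then $C_R$ is a Lefschetz function, and the Weil numbers which occur in it are algebraic integers.
\end{Thm}

\begin{Cor}\label{C:cond}
Let $D$ be a non-empty reduced divisor, let $s_1,\dots,s_l$ be distinct points of $X(\F_q)$ outside $D$, and let $b_1,\dots,b_l\geq0$. Consider the irreducible local systems of rank $n$ which have principal unipotent monodromy along $\ov D$, have Artin conductor $b_i$ at $s_i$, and are unramified elsewhere. Then the number of those fixed by $\si^m$ is a Lefschetz function of $m$.
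\end{Cor}

\begin{Emp}\label{E:a}
{\bf Notation.} Let $D=\{x\}$ with $x\in X(\F_q)$. For $j\geq1$ and a non-empty subset $\tau\subseteq\Z/j$, let $A_{j,\tau}(e)$ be the number of isomorphism classes of absolutely indecomposable chains of rank $j$ and type $\tau$ over $\F_{q^e}$. We set
\[
a_j(e):=\sum_{\emptyset\neq\tau\subseteq\Z/j}(-1)^{|\tau|-1}A_{j,\tau}(e).
\]
\end{Emp}

\begin{Thm}\label{T:formula}
Identity \eqref{Eq:formula} holds.
\end{Thm}

\begin{Emp}
{\bf Remarks.}

(a) The numbers $A_{j,\tau}(e)$ are given in \cite{Me} by an explicit generating function, in terms of $q$ and the Frobenius eigenvalues of $X$. Thus \eqref{Eq:formula}, applied to $X_m$, computes the counting function of a single rational point in every rank.

(b) As a check, let $g=1$ and $n=2$. Atiyah's classification gives $A_{2,\{0\}}(1)=A_{2,\{1\}}(1)=h$ and $A_{2,\{0,1\}}(1)=h(q+2)$, so that $a_2(1)=-hq$. The coefficient of $t^2$ on the right hand side of \eqref{Eq:formula} is $|(\Sym^2X)(\F_q)|+a_2(1)=h$. Hence $C_2=0$, in agreement with the fact that the quotient graph of an elliptic curve is a tree \cite{Ta}.
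\end{Emp}

\section{Completion of proofs}

\subsection{Proof of Theorem~\ref{T:geom}}

We use the notion of a \emph{fractional} function from Appendix~A.

\step1 We may assume that $N\neq\emptyset$. Indeed, otherwise we enlarge $N$ and pull $f$ back, which does not change the sum. Denote this sum by $\Phi(m)$. By Proposition~\ref{P:coh},
\[
(-1)^{r_m}\Phi(m)=\sum_j(-1)^j\langle H^j(\cM_m,\CC),f_m\rangle-\langle H^0(\cM_m,\CC),f_m\rangle.
\]

\step2 By the same proposition,
\[
\langle H^0(\cM_m,\CC),f_m\rangle=\frac{|\Pic^0(\F_{q^m})|}{|Z(\F_{q^m})|}\sum_{\gamma\in Z(\F_{q^m})}f_m(\gamma^{-1}).
\]
Since $f$ is geometric and $Z$ is connected, this function of $m$ is fractional by \ref{E:lef}.

\step3 Let $\widetilde Y_j$ be the algebraic space of pairs $(y,\gamma)\in Y_j\times G_{N'}$ such that $\gamma y=y$. The character of a permutation representation counts fixed points, so
\[
\bigl\langle\CC[Y_j(\F_{q^m})/K'_m],f_m\bigr\rangle=\frac1{|G_{N',m}|}\sum_{(y,\gamma)\in\widetilde Y_j(\F_{q^m})}f_m(\mathrm{pr}(\gamma)^{-1}).
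\]
The space $\widetilde Y_j$ is of finite type over $\F_q$ and does not depend on $m$. Hence this function is fractional as well. By Proposition~\ref{P:model}, so is the alternating sum in Step~1.

\step4 By \eqref{Eq:sign}, the sign $(-1)^{r_m}$ is a Lefschetz function. Thus $\Phi$ is fractional. It takes integer values, because each $f_m$ is a virtual character. The theorem now follows from Lemma~\ref{L:div}. \qed

\subsection{Proofs of Theorem~\ref{T:main} and Corollary~\ref{C:cond}}

\begin{proof}[Proof of Theorem~\ref{T:main}]
\step1 Let $D$ be the closed point of $X$ below a point $s$ at which $R_s$ is indecomposable. Along $\ov D$, the datum $R$ is a principal unipotent representation twisted by a $\si$-stable family of tame characters. By class field theory, this family corresponds to a character $\chi$ of the multiplicative group of the residue field of $D$.

Choose a closed point $s'\notin S$ and add it to $S$, with trivial monodromy. This does not change $\Irr(R)$. Choose a character $\chi'$ of the multiplicative group of the residue field of $s'$ which agrees with $\chi$ on $\F_q^\times$.

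The pair $(\chi^{-1},\chi')$ defines a character of the integral ideles which is trivial on $\F_q^\times$. It therefore extends to an idele class character of finite order. Tensoring with the corresponding tame local system of rank one commutes with $\si$. So we may assume that $R$ is principal unipotent along $\ov D$, and that $N:=S\smallsetminus D$ is non-empty.

\step2 Let $f$ be the geometric sequence which Proposition~\ref{P:test} attaches to $R|_{\ov N}$. By \ref{E:laf}, we have
\[
C_R(m)=\sum_{\pi\in\Pi_m}\langle\pi^{K(N)},f_m\rangle,
\]
so Theorem~\ref{T:geom} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:cond}]
Let $K_1(a)$ be the stabilizer of a primitive row vector modulo $\varpi^a$. For a generic representation $\pi_v$ of conductor $b$, we have
\[
\sum_{a\geq0}\dim\pi_v^{K_1(a)}\,t^a=\frac{t^b}{(1-t)^n}
\]
by \cite{Re}. Hence the pairing of $\pi_v$ with $\sum_{j\leq b_i}(-1)^j\binom nj\Ind_{K_1(b_i-j)}1$ is $1$ if $b=b_i$, and is $0$ otherwise.

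The character of $\Ind_{K_1(a)}1$ counts the fixed primitive vectors modulo $\varpi^a$, so these characters form a geometric sequence. It remains to apply Theorem~\ref{T:geom} and \ref{E:laf} to $N=\sum_ib_is_i$ and to the product of the above virtual characters.
\end{proof}

\subsection{Proof of Theorem~\ref{T:formula}}

Take $D=\{x\}$, $N=\emptyset$ and $m=1$, and write $\cM(n)$ for the space $\cM_1$ in rank $n$. Since $\deg x=1$, it consists of all filtered bundles of rank $n$ and degree zero. We write $\chi_c$ for the additive Euler characteristic of semialgebraic sets. It is invariant under semialgebraic bijections and satisfies Fubini's formula (see \cite[Chapter~4]{vdD}).

\step1 The space $\cM(n)$ is the quotient by $G_{N_0,1}$ of the space with level $N_0$, for any non-empty divisor $N_0$ disjoint from $x$. Taking invariants in Proposition~\ref{P:coh} and using \ref{E:laf}, we get
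\[
\chi(\cM(n))=h+(-1)^{n-1}C_n\qquad(n\geq2).
\]
Also $\chi(\cM(1))=h$. Fix $n$ and some $\rho>2(n-1)c$. The space $\cM(n)^{\leq\rho}$ is a compact polyhedron, so Proposition~\ref{P:retr} gives $\chi(\cM(n))=\chi_c(\cM(n)^{\leq\rho})$.

\step2 Let $\cI_j\subseteq\cM(j)$ be the locus of indecomposable objects. It is a union of open cells. By Lemma~\ref{L:van}, its points have all gaps at most $c$, so the union is finite.

By the Krull--Schmidt theorem, every $E\in\cM(n)$ can be written as $\bigoplus_iE_i[a_i]$ with $E_i\in\cI_{n_i}$ and $\sum_in_ia_i=0$. The multiset $\{E_i\}$ is uniquely determined by $E$. We obtain a piecewise linear map
\[
p:\cM(n)^{\leq\rho}\longrightarrow\bigsqcup_{\sum jk_j=n}\ \prod_j\Sym^{k_j}\cI_j.
\]
The fiber of $p$ over $\{E_i\}$ is the quotient of the set
\[
\Bigl\{(a_i):\ \sum_in_ia_i=0,\quad\max_i\bigl(\mu_{\max}(E_i)+a_i\bigr)-\min_i\bigl(\mu_{\min}(E_i)+a_i\bigr)\leq\rho\Bigr\}
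\]
by the finite group which permutes isomorphic summands. This set is a compact convex polytope, and it contains $0$ by the choice of $\rho$. Hence every fiber is compact and contractible, and has $\chi_c=1$.

Now Fubini's formula and Macdonald's formula \cite{Mac} for symmetric powers give
\begin{equation}\label{Eq:prod}
1+\sum_{n\geq1}\chi(\cM(n))\,t^n=\prod_{j\geq1}(1-t^j)^{-\chi_c(\cI_j)}.
\end{equation}

\step3 Automorphism groups of chains are connected. By Galois descent, the cells of $\cI_j$ therefore correspond to the $\si$-orbits of indecomposable chains over $\ov\F_q$ for which the product of the size of the orbit and the rank is $j$. An orbit of chains of type $\tau$ gives an open cell of dimension $|\tau|-1$.

Consider an orbit of size $b$ of chains of rank $j'$ and type $\tau$. Its contribution to the logarithm of the right hand side of \eqref{Eq:prod} is
\[
(-1)^{|\tau|-1}\sum_{i\geq1}\frac{t^{j'bi}}{i}=(-1)^{|\tau|-1}\sum_{e:\ b\mid e}b\,\frac{t^{j'e}}{e}.
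\]
The same orbit contributes $b$ to $A_{j',\tau}(e)$ if $b\mid e$, and $0$ otherwise. Summing over all orbits, we find that the logarithm equals $\sum_{j,e}a_j(e)t^{je}/e$. Together with Step~1, this proves \eqref{Eq:formula}. \qed

\appendix
\section{Lefschetz functions}

\subsection{The division lemma}

\begin{Emp}\label{E:lef}
{\bf Definitions.}

(a) A \emph{$q$-Weil number} is an algebraic number all of whose complex conjugates have absolute value $q^{w/2}$ for one integer $w$. Lefschetz functions form a ring.

(b) Let $\mathcal F$ be a mixed complex on an algebraic space $Y$ of finite type over $\F_q$. By Grothendieck's trace formula and \cite{De1}, the function $m\mapsto\sum_{y\in Y(\F_{q^m})}\Tr(\si^m,\mathcal F_y)$ is a Lefschetz function.

(c) We call a function \emph{fractional} if it has the form $u(m)/|H(\F_{q^m})|$, where $u$ is a Lefschetz function and $H$ is a connected algebraic group over $\F_q$. Fractional functions form a ring.
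\end{Emp}

We need the Hadamard quotient theorem of Pourchet and van der Poorten \cite{vdP,Ru}.

\begin{Thm}\label{T:had}
Let $u$ and $v$ be linear recurrence sequences of complex numbers such that $v(m)\neq0$ for all $m$. If all the quotients $u(m)/v(m)$ lie in a finitely generated ring, then they form a linear recurrence sequence.
\end{Thm}

\begin{Lem}\label{L:div}
A fractional function with integer values is a Lefschetz function, and the Weil numbers which occur in it are algebraic integers.
\end{Lem}

\begin{proof}
Write our function as $\Phi=u/v$ with $v(m)=|H(\F_{q^m})|$. By Theorem~\ref{T:had}, for large $m$ it coincides with a finite sum $\Psi(m)=\sum_jp_j(m)\beta_j^m$, where the $p_j$ are polynomials and the $\beta_j$ are non-zero. Such a sum is determined by its values at large $m$. Hence $v\Psi=u$ as formal sums, and so $\Phi(m)=\Psi(m)$ for all $m$.

Embed the ring of these formal sums in its completion, in which we allow infinite sums with $|\beta_j|\to0$. Since $H$ is geometrically irreducible,
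\[
v(m)=q^{m\dim H}\bigl(1-v'(m)\bigr),
\]
where $v'$ is a Lefschetz function involving only numbers of absolute value less than $1$. In the completion we therefore have
\[
\Psi=u\cdot q^{-m\dim H}\sum_{i\geq0}(v')^i.
\]
Comparing the two sides, we see that each $p_j$ is an integer constant and each $\beta_j$ is a Weil number.

Finally, $\sum_m\Phi(m)t^m$ is a rational function with integer Taylor coefficients. By Fatou's lemma, the $\beta_j$ with $p_j\neq0$ are algebraic integers.
\end{proof}

\end{document}
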